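\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\calT}{\mathcal T}
\newcommand{\calC}{\mathcal C}
\newcommand{\calN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{assumption}[theorem]{\bf Assumption}
\newtheorem{corollary}[theorem]{\bf Corollary}
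\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}

\begin{document}

\title[Three particles on a lattice]{Asymptotic completeness for three quantum particles on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three quantum particles on $\Z^d$, $d\ge2$, with arbitrary translation invariant interactions of finite range. For every value of the total quasimomentum we prove that the channel wave operators exist and are complete. We also prove that there is no singular continuous spectrum and that eigenvalues can accumulate only at a finite set. Nothing is assumed about the strength of the interactions, or about resonances and embedded eigenvalues of the pairs. The results apply to the three particle sectors of the Hubbard models and to three magnons in the Heisenberg ferromagnet. The proof uses a multichannel system of resolvent equations in the spirit of Pushnitski and Yafaev. We show that this system is Fredholm, uniformly up to the real axis, in norms which measure the flux carried by each channel.
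\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stationary and commutator methods}
A system of quantum particles is asymptotically complete if each of its states breaks up, at large times, into freely moving bound clusters. In Euclidean space there are two main routes to this property. The first is due to L.~D.~Faddeev \cite{Fa}, who replaced the three particle resolvent equation by a Fredholm system. In its classical form it requires the pairs to have no zero energy resonances. The second starts from Mourre's commutator estimate \cite{Mo}. It led I.~M.~Sigal and A.~Soffer \cite{SS} and G.~M.~Graf \cite{Gr} to completeness for any number of particles. Here it is essential that the kinetic energy is quadratic, so that the centre of mass of a cluster separates from its internal motion.

\subsection{Particles on a lattice}
Neither route is directly available on a lattice. The Hamiltonian of a pair depends on its quasimomentum. As the latter varies, bound states merge with the continuum, so resonances cannot be dismissed as non-generic. Moreover, there are no dilations, and collisions do not conserve the total velocity.

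For the Heisenberg ferromagnet, K.~Hepp \cite{He} constructed scattering states, and Graf and D.~Schenker \cite{GS} proved completeness for two magnons. Any number of magnons can be treated in the exactly solvable one-dimensional chain \cite{BT}. For non-quadratic kinetic energies in the continuum, Mourre estimates were obtained by J.~Derezi\'nski \cite{De} and C.~G\'erard \cite{Ge}. Completeness is known for charge transfer models \cite{Zi} and, at negative energies, for a particular three-body system \cite{BS}. Work on three lattice particles has dealt mainly with the location of the essential spectrum and with the Efimov effect; see \cite{ALM,La}. To our knowledge, outside perturbative situations, both completeness and the absence of singular continuous spectrum have remained open for three particles on $\Z^d$, $d\geq2$.

We prove both statements for all interactions of finite range (Theorems~\ref{thm.sp} and \ref{thm.sc}). We make no claim about $d=1$, interactions of infinite range, or more than three particles.

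\subsection{A multichannel scheme}
Our starting point is the paper \cite{PY} by A.~Pushnitski and D.~Yafaev, which gives a smooth form to a theorem of R.~S.~Ismagilov \cite{Is}. Its idea is to compare a sum of operators with their orthogonal sum, by means of the map $J$ which adds the components of a vector. This produces a system of resolvent equations with zero diagonal. The individual channels may then be large, and only products of \emph{different} channels need to be compact.

Let $H=H_0+V_1+V_2+V_3$, where $V_a$ are the pair interactions, and let $R_a(z)=(H_0+V_a-z)^{-1}$. In transposed form, the system of \cite[Appendix]{PY} reads
\begin{equation}\label{intro}
\rho_a+V_aR_a(z)\sum_{b\ne a}\rho_b=-V_aR_a(z)f,\qquad (H-z)^{-1}f=(H_0-z)^{-1}(f+J\rho).
\end{equation}
We follow the plan of \cite{PY}. We show that the system is Fredholm up to the real axis, use self-adjointness to see that solutions of the homogeneous system carry no flux, and deduce that they are eigenfunctions.

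\subsection{Comparison with the smooth theory}
The analysis in \cite{PY} rests on a diagonalisation of each channel which is H\"older continuous with exponent greater than $1/2$. We have no such diagonalisation, and three arguments take its place.

First, we never describe the singularities of the two particle problems. We use only that the group velocities at a given energy and pair momentum lie in an open half-space. By o-minimality, this fails for finitely many energies only.

Second, we measure $\rho_a$ by the flux of the wave it generates. A collision of finite range spreads the scattered wave over all directions, however strong the resonance is. For $d\ge2$ a second collision far from the origin is therefore improbable, and this makes \eqref{intro} Fredholm.

Third, this compactness comes with no rate, so the usual H\"older argument cannot exclude singular continuous spectrum. We show instead that the resolvent, rescaled to large distances, becomes an entire function of exponential type. Its imaginary part then has a double zero wherever the flux vanishes.

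\subsection{The structure of the paper}
Section~\ref{s2} collects auxiliary facts, and Section~\ref{s3} states the results. A single channel is studied in Section~\ref{s4}. The central estimate, on the interaction of two channels, is proved in Section~\ref{s5}. The proofs are completed in Section~\ref{s6}. The Appendix contains a geometric lemma needed only for $d=2$.

\section{Auxiliary facts}\label{s2}

Inner products are linear in the first argument, and $\jb x=(1+|x|^2)^{1/2}$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\subsection{Conjugate operators}
Let $\mathsf h$ be a bounded self-adjoint operator. We call a self-adjoint operator $A$ \emph{conjugate} to $\mathsf h$ on an open interval $I$ if $e^{itA}\mathsf he^{-itA}$ is $C^\infty$ in norm and $\one_I(\mathsf h)\,i[\mathsf h,A]\,\one_I(\mathsf h)\ge2\nu\one_I(\mathsf h)$ for some $\nu>0$.

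\begin{proposition}[{\cite[Theorem 1.1]{HSS}}]\label{HSS}
If $A$ is conjugate to $\mathsf h$ on $I$ and $g\in C_0^\infty(I)$, then
$$
\|\one(A\le s+\nu t)\,e^{-it\mathsf h}g(\mathsf h)\,\one(A\ge s)\|\le C\jb t^{-2},\qquad t\ge0,\ s\in\R.
$$
\end{proposition}

We need a resolvent estimate with different weights on the two sides.

\begin{lemma}\label{mixed}
Let $A$ and $A'$ be commuting operators, both conjugate to $\mathsf h$ on $I$, and let $0\le g\in C_0^\infty(I)$. Put $\mathsf r(z)=g(\mathsf h)(\mathsf h-z)^{-1}$. Then
$$
\|\jb{A/r}^{-1}\mathsf r(z)\jb{A'/r'}^{-1}\|\le C\sqrt{rr'},\qquad r,r'\ge1,\ \Im z\ne0.
$$
\end{lemma}

\begin{proof}
We may assume $\Im z>0$. Put $S=\jb{A-s}^{-2}$, $S'=\jb{A'-s'}^{-2}$, $P_+=\one(A\ge s)$ and $P_-=I-P_+$. Apply Proposition~\ref{HSS} to $(\mathsf h,A)$ and to $(-\mathsf h,-A)$. It gives $\|Se^{-it\mathsf h}g(\mathsf h)P_\pm\|\le C\jb t^{-2}$ for $\pm t\ge0$. With $s-\nu t/2$ in place of $s$, it gives the same bound for $Se^{-it\mathsf h}g(\mathsf h)S$. Integrating in $t$, we see that $S\mathsf r(z)P_+$, $S\mathsf r(\bar z)P_-$, $S\mathsf r(z)S$ and $S'\mathsf r(z)S'$ are uniformly bounded. Since $P_\pm$ commute with $S'$,
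$$
S\mathsf r(z)S'=S\mathsf r(z)P_+S'+S\mathsf r(\bar z)P_-S'+2iS(\Im\mathsf r(z))S'P_- .
$$
The last term is bounded by the Schwarz inequality, because $\Im \mathsf r(z)\ge0$. Thus $S\mathsf r(z)S'$ is bounded uniformly in $s,s',z$. It remains to use the inequality $\jb{A/r}^{-2}\le C\sum_{s\in\Z}\jb{s/r}^{-2}\jb{A-s}^{-4}$ on each side.
\end{proof}

\subsection{Definable functions}
``Definable'' will mean definable in the structure $\R_{\rm an,exp}$. This structure is o-minimal and has analytic cell decomposition \cite{DM}. In particular, a definable subset of $\R$ is finite or contains an interval, and the finite sets in a definable family have bounded cardinality. Points can be chosen definably from a definable family of non-empty sets. A definable function is analytic outside a closed set of measure zero.

A function is \emph{constructible} if it is a finite sum of products of globally subanalytic functions and logarithms of such functions. Constructible functions are definable.

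\begin{proposition}[\cite{CLR}; see also \cite{CM}]\label{CLR}
Let $f(u,q)$ be globally subanalytic. Then the set of $u$ for which $f(u,\cdot)$ is integrable is globally subanalytic, and on this set $\int f(u,q)\,dq$ is constructible.
\end{proposition}

By Puiseux expansion, a constructible function of $\eta>0$ which tends to zero as $\eta\to0$ is $O(\eta^\sigma)$ for some $\sigma>0$.

\subsection{A Bernstein inequality}
The next lemma is of a known type; compare \cite{RY}. Its point is that the components of $e$ may become linearly dependent for some $u$.

\begin{lemma}\label{Bern}
Let $e(y,u)$ be a $\C^m$-valued function, real analytic near the origin of $\R^n\times\R^{n'}$. If $r$ is small enough, then for all $c\in\C^m$ and $|u|\le r$ the function $f(y)=c\cdot e(y,u)$ satisfies
$$
\sup_{|y|\le r}|\partial^\alpha f(y)|^2\le C_\alpha\int_{|y|\le r}|f(y)|^2dy .
$$
\end{lemma}

\begin{proof}
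Write $e=\sum y^\alpha e_\alpha(u)$, and let $\mathcal O$ be the ring of germs of analytic functions of $(y,u)$. It is Noetherian, so the submodule of $\mathcal O^m$ generated by all $e_\alpha$ is generated by those with $|\alpha|\le N$. By Krull's intersection theorem, $e$ belongs to this submodule. Hence, on a fixed complex neighbourhood of the ball $|y|\le r$,
$$
|f|\le C\sum_{|\alpha|\le N}|\partial^\alpha f(0)|.
$$
If $f\neq0$, normalise the last sum to be $1$. The normalised functions form a normal family with no zero limit. So their derivatives are bounded above, and their $L^2$ norms on the real ball are bounded below.
\end{proof}

\section{Main results}\label{s3}

\subsection{The Hamiltonian}
The particles have positions $x_1,x_2,x_3\in\Z^d$ and quasimomenta $p_1,p_2,p_3\in\T^d$. The free Hamiltonian $H_0$ is multiplication by
$$
E(p)=\omega_1(p_1)+\omega_2(p_2)+\omega_3(p_3).
$$
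Below $(a,b,c)$ is a permutation of $(1,2,3)$. The pair $\{b,c\}$ is labelled by $a$, and $x^a=\pm(x_b-x_c)$ is its relative coordinate. An \emph{interaction of finite range} of a group of particles is a self-adjoint operator which acts on these particles only, commutes with their simultaneous translations, and whose matrix elements vanish unless all their initial and final positions are within a fixed distance of each other.

\begin{assumption}\label{ass}
\begin{enumerate}[\rm(i)]
\item $d\ge2$, and $\omega_j$ are real trigonometric polynomials.
\item Each map $v_j=\nabla\omega_j:\T^d\to\R^d$ takes every value at most finitely many times.
\item If $d=2$, then $\omega_j(p)=-\tau_j(\cos p^1+\cos p^2)$ with $\tau_j\ne0$.
\item $V_a$, $a=1,2,3$, is an interaction of finite range of the pair $a$, and $V_\infty$ is an interaction of finite range of all three particles.
\end{enumerate}
\end{assumption}

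Lattice Laplacians with arbitrary masses satisfy (i)--(iii) for every $d\ge2$. We set
$$
H_a=H_0+V_a,\qquad H=H_0+V_1+V_2+V_3+V_\infty .
$$
These operators are fibred over the total quasimomentum $P$. We fix $P$ and keep the same notation for the fibres. They act in
$$
\mathcal H=L^2(\M)\cong\ell^2(\Z^{3d}/\Z^d),\qquad \M=\{p:p_1+p_2+p_3=P\}.
$$
Their resolvents are denoted by $R_0(z)$, $R_a(z)$ and $R(z)$. We put $|x|^2=\sum_a|x^a|^2$, $\one_L=\one(|x|\le L)$ and $\chi_L=\chi(|x|/L)$. The operator $V_a$ is supported in a slab $|x^a|\le r_0$, and $V_\infty$ is a finite matrix.

\subsection{Spectral and scattering theory}

\begin{theorem}\label{thm.sp}
Let Assumption~$\ref{ass}$ hold. For every $P$ there is a finite set $\calT\subset\R$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The eigenvalues of $H$ outside $\calT$ have finite multiplicities and can accumulate only at $\calT$.
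\item For $s>1/2$, the function $\jb x^{-s}R(z)\jb x^{-s}$ extends norm continuously from each half-plane to $\R\setminus(\calT\cup\sigma_p(H))$.
\item $H$ has no singular continuous spectrum.
\end{enumerate}
\end{theorem}

The operator $H_a$ commutes with $k=p_a$, so $H_a=\int^\oplus h_a(k)\,dk$. Let $\Pi_a$ be the projection onto the vectors $\phi$ in the absolutely continuous (a.c.) subspace of $H_a$ such that $\phi(k)$ lies in the pure point subspace of $h_a(k)$ for almost all $k$. In these states the pair $a$ is bound. We also set $\Pi_0=I$.

\begin{theorem}\label{thm.sc}
Let Assumption~$\ref{ass}$ hold. For every $P$:
\begin{enumerate}[\rm(i)]
\item The wave operators
$$
W_j^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_j}\Pi_j,\qquad j=0,1,2,3,
$$
exist. For each sign their ranges are mutually orthogonal.
\item The system is asymptotically complete:
$$
\mathcal H=\mathcal H_{\rm pp}(H)\oplus\bigoplus_{j=0}^3\Ran W_j^\pm .
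$$
\end{enumerate}
\end{theorem}

Integration over $P$ gives completeness in $\ell^2(\Z^{3d})$, with $\int^\oplus\mathcal H_{\rm pp}\,dP$ as the channel of three bound particles. The operator $-H$ also satisfies Assumption~\ref{ass}, so we consider only $\Im z>0$ and $t\to+\infty$.

\subsection{Examples}
For identical particles the theorems restrict to every symmetry type. Taking $V_a=U\one(x^a=0)$, we obtain the three particle sectors of the Bose and Fermi Hubbard models, for all $U\in\R$.

Up to a constant, the three magnon sector of the spin $1/2$ Heisenberg (or XXZ) model is the restriction of $\Theta(H_0+\sum_a U(x^a))\Theta$ to the symmetric functions in $\Ran\Theta$. Here $U$ has finite support, $\Theta=\Theta_1\Theta_2\Theta_3$ and $\Theta_a=\one(x^a\ne0)$. Define $V_a$ by compressing the Hamiltonian of the pair $a$ with $\Theta_a$. Then $H_0+\sum V_a$ commutes with $\Theta$ and agrees with the magnon Hamiltonian on $\Ran\Theta$, up to a finite matrix. We cancel this matrix by $V_\infty$. So the theorems apply to three magnons as well.

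\section{A single channel}\label{s4}

We use the coordinates $(k,q)=(p_a,p_b)$ on $\M$. Up to signs, $i\nabla_k$, $i\nabla_q$ and $i(\nabla_k-\nabla_q)$ are the operators $x^b$, $x^a$ and $x^c$. We have
$$
h(k):=h_a(k)=E(k,\cdot)+V(k),
$$
where $V(k)$ is a finite matrix in the basis $e^{inq}$ whose entries are trigonometric polynomials in $k$. The relative velocity of the pair $a$ vanishes on the null set
$$
\calC_a=\{\nabla_qE=0\}=\{p\in\M:v_b(p_b)=v_c(p_c)\}.
$$

\subsection{Thresholds}
Let $\mathcal V_a(k,\lambda)\subset\R^d$ consist of the vectors $\nabla_kE(k,q)$, where $(k,q)\in\calC_a$ and $E(k,q)=\lambda$, and of the vectors $(\nabla h(k)\phi,\phi)$, where $h(k)\phi=\lambda\phi$ and $\|\phi\|=1$.

\begin{definition}
A point $\lambda$ belongs to $\calT$ if, for some $a$ and $k$, either $E(k,\cdot)\equiv\lambda$ or $0$ lies in the convex hull of $\mathcal V_a(k,\lambda)$. For $d=2$ we add the finitely many points excluded in Lemma~\ref{d2}.
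\end{definition}

At a point of $\calC_a\cap\calC_b$ the gradient of $E$ vanishes, so $E(\calC_a\cap\calC_b)\subset\calT$.

\begin{lemma}\label{thr}
The set $\calT$ is finite.
\end{lemma}

\begin{proof}
If $E(k,\cdot)$ is constant, then $v_c(P-k)=v_b(0)$, which leaves finitely many $k$. If $E(k,\cdot)\not\equiv\lambda$, every solution of $h(k)\phi=\lambda\phi$ has the form
\begin{equation}\label{eigf}
\phi(q)=(E(k,q)-\lambda)^{-1}\sum_{|n|\le r_0}c_ne^{inq}.
\end{equation}
By Proposition~\ref{CLR}, the set of $(k,\lambda,c)$ for which \eqref{eigf} is a normalised eigenvector is definable, and so is the function $(\nabla h(k)\phi,\phi)$ on this set. By Carath\'eodory's theorem, the convex hull condition involves only $d+1$ vectors. Hence it defines a definable set of $\lambda$.

Suppose this set is infinite. Then on some interval we can choose $k$, and the $d+1$ points $q$ or coefficient vectors $c$, as analytic functions of $\lambda$. For a point $q(\lambda)$, differentiation of $E(k,q)=\lambda$ gives $k'(\lambda)\cdot\nabla_kE=1$. An eigenvector $\phi_\lambda$ is continuous in $L^2$, since $\phi_\mu\to\phi_\lambda$ almost everywhere as $\mu\to\lambda$ and the norm is constant. Dividing the identity
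$$
(\mu-\lambda)(\phi_\mu,\phi_\lambda)=\big((h(k(\mu))-h(k(\lambda)))\phi_\mu,\phi_\lambda\big)
$$
by $\mu-\lambda$, we get $k'(\lambda)\cdot(\nabla h\,\phi_\lambda,\phi_\lambda)=1$. So all $d+1$ vectors have scalar product $1$ with $k'(\lambda)$, and $0$ is not in their convex hull. This is a contradiction.
\end{proof}

\subsection{Resolvent estimates}
From now on we fix $\lambda_0\notin\calT$ and a small compact interval $\Delta$ centred at $\lambda_0$. Unless stated otherwise,
$$
z=\lambda+i\eps,\qquad\lambda\in\Delta,\quad0<\eps\le1,
$$
and all constants are independent of $z$. In the manner of Agmon and H\"ormander \cite{AH}, put
$$
\|w\|_*=\sup_{r\ge1}r^{-1/2}\|\jb{x/r}^{-1}w\|,\qquad[f]=\inf_{r\ge1}r^{1/2}\|\jb{x/r}f\|.
$$
Then $|(w,f)|\le\|w\|_*[f]$. Given a real function $\theta_a\in C^\infty(\M)$, let $\mathcal Q_a$ be the family of operators
\begin{equation}\label{Q}
\sqrt\eps\,I,\qquad r^{-1/2}\jb{x/r}^{-1},\qquad r^{-1/2}\jb{x^b/r}^{-1}\theta_a\qquad(r\ge1,\ b\ne a).
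\end{equation}

\begin{proposition}\label{chan}
One can choose $\Delta$, a function $0\le g\in C_0^\infty(\R)$ equal to $1$ near $\Delta$, a number $\tau>0$ and functions $\theta_a$ with the following properties. Each $\theta_a$ equals $1$ near $\calC_a\cap E^{-1}(\Delta)$ and vanishes near $\calC_b$, $b\ne a$. For $j=0$ and $j=a$,
\begin{align}
\|QR_j(z)Q'^*\|&\le C,&&Q,Q'\in\mathcal Q_a,\label{c1}\\
|(g(H_j)R_j(z)f,f')|&\le C[f][f'],&&\text{all $z$ with }\Im z>0,\label{c2}\\
\|\one_Le^{-itH_j}g(H_j)\one_L\|&\le Ct^{-2},&&t\ge\tau L,\ L\ge1.\label{c3}
\end{align}
\end{proposition}

\begin{proof}
We treat $j=a$. The same construction, with $V=0$, serves for $j=0$.

1. Fix $k_0$. By \eqref{eigf}, the kernel of $h(k_0)-\lambda_0$ is finite dimensional, so $\mathcal V_a(k_0,\lambda_0)$ is compact. Choose a unit vector $\xi$ and $c>0$ such that $\xi\cdot v\ge4c$ on this set. Let $Z$ be the set of critical points of $E(k_0,\cdot)$ at the level $\lambda_0$. Choose a smooth function $0\le\varphi(q)\le1$, equal to $1$ near $Z$ and supported where $\xi\cdot\nabla_kE(k_0,q)>3c$ and $|\nabla_qE(k_0,q)|<c$. Choose also $0\le\varphi_1(q)\le1$, equal to $1$ near $Z$ and supported in the interior of $\{\varphi=1\}$. Consider the vector fields
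$$
X=\xi\cdot\nabla_k+M(1-\varphi(q))\nabla_qE(k_0,q)\cdot\nabla_q,\qquad X'=X-\varphi_1(q)\,\xi\cdot\nabla_q .
$$
Their flows commute. For large $M$, both $XE$ and $X'E$ are at least $2c$ at all points $(k_0,q)$ where $E=\lambda_0$. Put $A=i(X+\frac12\operatorname{div}X)$, and define $A'$ similarly. The next two steps apply to $A'$ as well as to $A$.

2. The commutator $i[H_a,A]$ has fibres $\mathcal B(k)$, equal to $XE$ plus an operator of finite rank. By the virial theorem, the $q$-part of $X$ does not contribute to the expectation of $\mathcal B(k_0)$ in an eigenvector. Hence $(\mathcal B(k_0)\phi,\phi)\ge4c\|\phi\|^2$ if $h(k_0)\phi=\lambda_0\phi$. We claim that, for some $M_1$,
\begin{equation}\label{mourre}
\mathcal B(k_0)+M_1(h(k_0)-\lambda_0)^2\ge c .
\end{equation}
Otherwise there are unit vectors $u_n$ with $(h(k_0)-\lambda_0)u_n\to0$ and $(\mathcal B(k_0)u_n,u_n)<c$. Along a subsequence, $u_n=\phi+u_n'$, where $h(k_0)\phi=\lambda_0\phi$ and $u_n'\to0$ weakly. Then $(E(k_0,\cdot)-\lambda_0)u_n'\to0$. Therefore $\liminf(\mathcal B(k_0)u_n,u_n)\ge2c$, a contradiction.

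3. By \eqref{mourre}, for small $\eta$ and $|k-k_0|\le4\eta$ we have $\mathcal B(k)\ge c/2$ on the spectral subspace $|h(k)-\lambda_0|\le2\eta$. To make this estimate global, consider the fibred operator
$$
\mathsf h(s,k')=h(k_0+\kappa(s)\xi+k')+\gamma(s),\qquad s\in\R,\quad k'\perp\xi,\quad|k'|<\eta .
$$
Here $\kappa\in C_0^\infty(\R)$, $|\kappa|\le3\eta$, and $\kappa(s)=s$ for $|s|\le2\eta$. The function $\gamma$ is smooth, odd and non-decreasing. It vanishes on $[-\eta,\eta]$ and equals a large constant $\Gamma$ for $s\ge2\eta$. We require $\gamma'\ge c+\sup\|\mathcal B(k)\|$ wherever $\eta\le|\gamma|\le\Gamma-1$. The fibres with $|\gamma|>\Gamma-1$ have no spectrum near $\lambda_0$. On all other fibres the commutator is $\mathcal B+\gamma'$. Hence $A$ and $A'$ are conjugate to $\mathsf h$ on $(\lambda_0-\eta,\lambda_0+\eta)$. Moreover, $\mathsf h$ coincides with $H_a$ over the ball $|k-k_0|<\eta$.

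4. Take $\eta$ so small that $\varphi_1=1$ near all points of $\calC_a\cap E^{-1}(\lambda_0)$ over this ball. Choose a finite partition of unity $\sum\beta(k)^2=1$ subordinate to such balls. Let $g$ be supported in all the corresponding intervals. Let $\theta_a$ equal $1$ near $\calC_a\cap E^{-1}(\lambda_0)$, with support so close to this set that it avoids $\calC_b$ and $\calC_c$, and that $\varphi_1=1$ on $\supp\beta\theta_a$ for each $\beta$. Finally, shrink $\Delta$. On $\supp\beta\theta_a$ we have $A=\pm\xi\cdot x^b$ and $A'=\pm\xi\cdot x^c$. Thus the operators
$$
\jb{A/r}\beta\jb{x/r}^{-1},\qquad\jb{A/r}\beta\theta_a\jb{x^b/r}^{-1},\qquad\jb{A'/r}\beta\theta_a\jb{x^c/r}^{-1}
$$
are bounded uniformly in $r\ge1$. Now Lemma~\ref{mixed} gives \eqref{c2}. Since $(I-g(H_a))R_a(z)$ is bounded, it also gives \eqref{c1} when $Q,Q'\ne\sqrt\eps I$. The remaining cases follow from $\eps R_a^*R_a=\Im R_a$.

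5. Let $\mathcal A$ be $A$ regarded as a differential operator on $\M$. Then $A\beta=\beta\mathcal A+\beta'$, where $\beta'=i\xi\cdot\nabla\beta$. For $1\le r\le3s$ we have $\|\mathcal A\one_r\|\le C_0s$ and, since the coefficients are smooth, $\|(I-\one_{r+\sqrt s})\mathcal A\one_r\|\le C/s$. So the quantity $n_\beta(r)=\|\one(|A|\ge2C_0s)\beta\one_r\|$ satisfies
$$
n_\beta(r)\le\tfrac12n_\beta(r+\sqrt s)+Cs^{-1}n_{\beta'}(r)+Cs^{-2}.
$$
Iterating $\lfloor\sqrt s\rfloor$ times, we get $n_\beta(r)\le Cs^{-1}n_{\beta'}(r+s)+Cs^{-2}$ for $r\le2s$. The same holds for $\beta'$, whence $n_\beta(s)\le Cs^{-2}$. Take $s=\nu t/(4C_0)$ and apply Proposition~\ref{HSS} between the levels $\mp2C_0s$. This proves \eqref{c3}.
\end{proof}

By \eqref{c3}, each matrix element of $R_j(z)$ is uniformly continuous in $z$.

\section{Interaction of two channels}\label{s5}

\subsection{The flux norm}
Fix any $r_0$ such that the slabs $|x^a|\le r_0$ support the interactions. Let $\mathcal Y_a$ be the space of $\rho\in\mathcal H$ supported in the $a$-th slab. Set
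$$
\|w\|_a=\sup_{Q\in\mathcal Q_a}\|Qw\|,\qquad\tn\rho_a=\|R_0(z)\rho\|_a .
$$
For fixed $z$ these norms are equivalent to that of $\mathcal H$. Since $H_0$ has finite range, $\|\rho\|_*\le C\tn\rho_a$. By \eqref{c1} and the resolvent identity, replacing $z$ by $\bar z$ changes $\tn\rho_a$ by at most a constant factor.

\begin{theorem}\label{link}
Let $a\ne b$. For every $\delta>0$ there is $C_\delta$ such that, for all $\rho\in\mathcal Y_b$ and $\rho'\in\mathcal Y_a$,
\begin{equation}\label{linkeq}
|(R_0(z)\rho,\rho')|\le\delta\tn\rho_b\tn{\rho'}_a+C_\delta\|\jb x^{-2}\rho\|\,\|\jb x^{-2}\rho'\|.
\end{equation}
\end{theorem}

In the coordinates $(k,q)$, the vectors $\rho$ and $\rho'$ are finite sums
$$
\rho=\sum_nc_n(q)e^{ink},\qquad\rho'=\sum_nc_n'(k)e^{inq}.
$$
By a \emph{smooth image} of $\rho$ we mean a function $\sum c_n(q)g_n(k,q;z)$, where the $g_n$ do not depend on $\rho$ and are bounded in $C^\infty(\M)$ uniformly in $z$. Smooth images of $\rho'$ are defined in the same way. The inner product of two such images is a sum of forms in $c_n$, $c'_{n'}$ with smooth kernels. It is therefore bounded by the last term in \eqref{linkeq}. We call such terms \emph{negligible}.

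\subsection{Two lemmas}
The first lemma says that the on-shell part of $\rho$ is controlled, with all its derivatives in $k$, by the flux.

\begin{lemma}\label{shell}
Let $\psi\in C^\infty(\M)$ vanish near $\calC_b$. Then $\psi\rho=F+(E-z)G$, where $F$ and $G$ are smooth images of $\rho$ supported in $\supp\psi$, and
\begin{equation}\label{Fbd}
\int\sup_k|\partial_k^\alpha F(k,q)|^2dq\le C_\alpha\,\eps\|R_0(z)\rho\|^2\le C_\alpha\tn\rho_b^2 .
\end{equation}
\end{lemma}

\begin{proof}
By compactness, we may assume that $\lambda$ is close to a given $\lambda_1$ and that $\psi$ is supported near a given point of $\M$. If $E\ne\lambda_1$ at this point, take $F=0$. Otherwise, since $\nabla_kE\ne0$ there, we have analytic coordinates $(E,y,q)$, $y\in\R^{d-1}$, in a box $O$ around the point. Let $\rho_\lambda(y,q)$ be the value of $\rho$ at $E=\lambda$. Put
$$
G=\psi\,\frac{\rho-\rho_\lambda}{E-\lambda},\qquad F=\psi\rho_\lambda+i\eps G .
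$$
These are smooth images of $\rho$, and $\psi\rho=F+(E-z)G$. Since $\|\rho\|\le C\|R_0(z)\rho\|$, the term $\eps G$ satisfies \eqref{Fbd}. Further, $|\rho-\rho_\lambda|\le C|E-\lambda|\sum|c_n(q)|$, so that
$$
\iint|\rho_\lambda|^2dy\,dq\le C\eps\int_O\frac{|\rho_\lambda|^2}{|E-z|^2}\le C\eps\big(\|R_0(z)\rho\|^2+\|\rho\|^2\big).
$$
It remains to apply Lemma~\ref{Bern} to $\rho_\lambda(\cdot,q)$, with the parameter $u=(\lambda,q)$.
\end{proof}

The second lemma concerns the long time part of the free resolvent,
$$
r_T=i\int_0^\infty(1-\chi(t/T))e^{-it(E-z)}dt .
$$
For fixed $T$, the function $(E-z)^{-1}-r_T$ is bounded in $C^\infty(\M)$ uniformly in $z$.

\begin{lemma}\label{osc}
Let $\psi\in C^\infty(\M)$ vanish near $\calC_a\cup\calC_b$. Then the norm of the integral operator in $L^2(\T^d)$ with kernel $\psi(k,q)r_T(k,q)$ tends to zero as $T\to\infty$, uniformly in $z$.
\end{lemma}

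\begin{proof}
The operator is the sum over $S=2T,4T,\dots$ of the operators $K_S$ with kernels
$$
K_S(k,q)=i\psi\int_0^\infty(\chi(t/S)-\chi(2t/S))e^{-it(E-z)}dt .
$$
We have $|K_S|\le C|\psi|\,w_S(E-\lambda)$, where $w_S(s)=S\jb{Ss}^{-2}$. Both $\nabla_kE$ and $\nabla_qE$ are non-zero on $\supp\psi$. So integration by parts gives $K_S=P_SK_SP_S+O(S^{-1})$, where $P_S$ projects onto the Fourier modes with $S/C\le|n|\le CS$. These projections have bounded overlap. It therefore suffices to show that $\|K_S\|\to0$ uniformly in $z$.

The kernel of $K_SK_S^*$ is an integral over $t,t',q$ with the phase $tE(k,q)-t'E(k',q)$. Let
$$
D(k,k',q)=|\nabla_qE(k,q)\wedge\nabla_qE(k',q)|^2,
$$
and split the integral using $\chi(D/\eta)$. Where $D\ge\eta$, the $q$-gradient of the phase has length at least $c_\eta S$, so this part tends to zero. To the other part we apply Schur's test:
$$
\|K_S\|^2\le o(1)+C\sup_k\iint_{D\le2\eta}|\psi(k,q)\psi(k',q)|\,w_S(E(k,q)-\lambda)\,w_S(E(k',q)-\lambda)\,dq\,dk' .
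$$
If the claim were false, the last integral would stay bounded below along sequences $S_n\to\infty$, $\eta_n\to0$, $k_n\to k$, $\lambda_n\to\lambda$. The map $(q,k')\mapsto(E(k,q),E(k',q))$ is a submersion on the support of the integrand. So the measures converge weakly to a bounded density on the manifold $E(k,q)=E(k',q)=\lambda$. The set $D=0$ would then have positive measure in this manifold.

Fix $q$. If $D=0$, then $\nabla_qE(k',q)=v_b(q)-v_c(P-k'-q)$ lies on the line spanned by $\nabla_qE(k,q)$. By Assumption~\ref{ass}(ii), this confines $k'$ to a semialgebraic set of dimension at most one. For $d\ge3$ such a set is null in the hypersurface $E(\cdot,q)=\lambda$. For $d=2$, Lemma~\ref{d2} gives the same conclusion for all but finitely many $q$. In both cases $\{D=0\}$ is null by Fubini's theorem, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{link}}
For fixed $q$, the condition $(k,q)\in\calC_a$ means $v_c(P-k-q)=v_b(q)$. It has a uniformly bounded number of solutions $k_i$. For small $\eta>0$, form the functions $1-\prod_i(1-\chi(|k-k_i|/\eta))$, and glue them by a sufficiently fine partition of unity in $q$. We obtain $\vartheta\in C^\infty(\M)$, equal to $1$ near $\calC_a$, such that
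\begin{equation}\label{theta}
\sup_q\int\big(|\vartheta|^2+\eta^2|\nabla_k\vartheta|^2\big)dk\le C\eta^d .
\end{equation}
Construct $\vartheta'$ in the same way with $a$ and $b$ interchanged. Write $1=\vartheta\theta_a^2+\vartheta'\theta_b^2+\psi$, and split $(R_0(z)\rho,\rho')$ accordingly.

By Lemma~\ref{shell}, $\theta_a\rho=F+(E-z)G$. So the first term is
$$
(\vartheta F,\theta_aR_0(\bar z)\rho')+(\vartheta\theta_aG,\rho').
$$
The second summand is negligible. For the first, we use the last operator in \eqref{Q} with $r=1/\eta$. By \eqref{Fbd} and \eqref{theta}, this summand is at most
$$
C\eta^{-1/2}\|\jb{\eta x^b}\vartheta F\|\,\tn{\rho'}_a\le C\eta^{(d-1)/2}\tn\rho_b\tn{\rho'}_a .
$$
The term with $\vartheta'\theta_b^2$ is symmetric. Since $d\ge2$, we can fix $\eta$ so that $C\eta^{(d-1)/2}\le\delta/3$.

The function $\psi$ vanishes near $(\calC_a\cup\calC_b)\cap E^{-1}(\Delta)$. Hence $\psi=\psi_0+\psi_1\psi_2^2$, where $\psi_0$ vanishes near $E^{-1}(\Delta)$, and $\psi_1,\psi_2$ are real and vanish near $\calC_a\cup\calC_b$. The term with $\psi_0$ is negligible. Apply Lemma~\ref{shell} to $\psi_2\rho$ and, at the point $\bar z$, to $\psi_2\rho'$. For any fixed $T$, what remains is $(\psi_1r_TF,F')$ plus negligible terms. Expand
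$$
F=\sum_{n\in\Z^d}e^{ink}F_n(q),\qquad F'=\sum_{n\in\Z^d}e^{inq}F_n'(k).
$$
By \eqref{Fbd}, $\sum\|F_n\|\le C\tn\rho_b$ and $\sum\|F_n'\|\le C\tn{\rho'}_a$. So for large $T$, Lemma~\ref{osc} gives $|(\psi_1r_TF,F')|\le\frac\delta3\tn\rho_b\tn{\rho'}_a$. \qed

\begin{corollary}\label{tail}
There are numbers $\delta_N\to0$ such that, for $a\ne b$, $\rho\in\mathcal Y_b$ and $\rho'\in\mathcal Y_a$,
\begin{align}
|(R_0(z)(1-\chi_N)\rho,\rho')|&\le\delta_N\tn\rho_b\tn{\rho'}_a,\label{t1}\\
\tn{V_aR_a(z)(1-\chi_N)\rho}_a&\le\delta_N\tn\rho_b .\label{t2}
\end{align}
Moreover, $\tn{V_aR_a(z)f}_a\le C[f]$.
\end{corollary}

\begin{proof}
The last statement follows from $R_0V_aR_a=R_0-R_a$ and \eqref{c1}. Let $w=R_0\rho$. Then $R_0\chi_N\rho=\chi_Nw-R_0[H_0,\chi_N]w$. The vector $f=[H_0,\chi_N]w$ is supported in $|x|\le CN$ and has norm at most $CN^{-1/2}\|w\|_*$. Hence $[f]\le C\|w\|_*$. Since the Fourier coefficients of $\theta_b$ decay rapidly, also $\|[\theta_b,\chi_N]w\|\le CN^{-1/2}\|w\|_*$. With \eqref{c1}, these bounds give $\tn{\chi_N\rho}_b\le C\tn\rho_b$ uniformly in $N$. In addition, $\|\jb x^{-2}(1-\chi_N)\rho\|\le CN^{-1}\tn\rho_b$. So \eqref{t1} follows from Theorem~\ref{link}.

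For $Q\in\mathcal Q_a$ and $u\in\mathcal H$ put $\rho'=V_aR_a(\bar z)Q^*u$. By \eqref{c1}, $\tn{\rho'}_a\le C\|u\|$. Since $R_0V_aR_a=R_aV_aR_0$,
$$
(QR_0V_aR_a(1-\chi_N)\rho,u)=(R_0(1-\chi_N)\rho,\rho').
$$
Thus \eqref{t1} implies \eqref{t2}, after multiplying $\delta_N$ by a constant.
\end{proof}

\section{Proofs of Theorems~\ref{thm.sp} and \ref{thm.sc}}\label{s6}

\subsection{Fredholm resolvent equations}
We first add an absorbing term near the origin. Fix $N_0$ with $\delta_{N_0}\le1/4$. Let $B=\one_{N_1}$, with $N_1$ so large that $V_\infty=BV_\infty B$ and $\chi_{N_0}V_a=\chi_{N_0}V_aB$ for all $a$. Put
$$
\wt H=H-iB,\qquad\wt R(z)=(\wt H-z)^{-1},\qquad\wt V=V_\infty-iB .
$$
Let $\mathcal Y=\mathcal Y_1\oplus\mathcal Y_2\oplus\mathcal Y_3\oplus\Ran B$. For $\rho=(\rho_1,\rho_2,\rho_3,\rho_\infty)\in\mathcal Y$ set
$$
\tn\rho=\sum_{a=1}^3\tn{\rho_a}_a+\|\rho_\infty\|,\qquad J\rho=\rho_1+\rho_2+\rho_3+\rho_\infty .
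$$
Define $\mathbf K(z):\mathcal Y\to\mathcal Y$ and $\mathbf G(z):\mathcal H\to\mathcal Y$ by
\begin{align*}
(\mathbf K\rho)_a&=-V_aR_a(J\rho-\rho_a),&(\mathbf K\rho)_\infty&=-\wt VR_0J\rho,\\
(\mathbf Gf)_a&=-V_aR_af,&(\mathbf Gf)_\infty&=-\wt VR_0f .
\end{align*}
By Corollary~\ref{tail}, $\tn{\mathbf Gf}\le C[f]$ and
\begin{equation}\label{comp}
\sup_z\|\mathbf K(z)(1-\chi_N)\|\to0,\qquad N\to\infty .
\end{equation}
For the last component we use \eqref{t1} with a larger $r_0$, so that the slabs contain the support of $B$. Since $\chi_N$ has finite rank, $\mathbf K(z)$ is compact and uniformly bounded.

\begin{lemma}\label{inv}
The operators $(I-\mathbf K(z))^{-1}$ exist and are uniformly bounded, and
\begin{equation}\label{res}
\wt R=R_0+R_0J(I-\mathbf K)^{-1}\mathbf G .
\end{equation}
\end{lemma}

\begin{proof}
Let $(I-\mathbf K)\rho=\sigma$. Put $\rho'=\mathbf K\rho$ and $u=R_0J\rho$. The resolvent identity for $H_0$, $H_a$ gives
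\begin{equation}\label{rho}
\rho_a'=-V_a(u-R_0\sigma_a),\qquad\rho_\infty'=-\wt Vu .
\end{equation}
Hence $\|\chi_{N_0}\rho_a\|+\|\rho_\infty\|\le C\tn\sigma+C\|Bu\|$. Together with \eqref{t2} for $N=N_0$, this yields
$$
\tn\rho\le\tfrac12\tn\rho+C\tn\sigma+C\|Bu\| .
$$
By \eqref{rho}, the numbers $(u-R_0\sigma_a,\rho_a')$ are real, and $\Im(u,\rho'_\infty)=-\|Bu\|^2$. Since $R_0J\rho'=u-R_0J\sigma$,
$$
0\le\Im(R_0J\rho',J\rho')=-\|Bu\|^2-\Im(R_0J\sigma,\rho_\infty')-\sum_{a=1}^3\Im(R_0(J\sigma-\sigma_a),\rho_a').
$$
The last sum pairs different channels only. By Theorem~\ref{link} and \eqref{c1}, $\|Bu\|^2\le C\tn\sigma\,\tn{\rho'}$. Therefore $\tn\rho\le C\tn\sigma$, and the Fredholm alternative gives the first claim. If $\rho=\mathbf K\rho+\mathbf Gf$ and $u=R_0(f+J\rho)$, then, as in \eqref{rho}, $\rho_a=-V_au$ and $\rho_\infty=-\wt Vu$. So $(\wt H-z)u=f$, which is \eqref{res}.
\end{proof}

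\begin{proposition}\label{approx}
We have $\|\wt R(z)f\|_*+\sqrt\eps\|\wt R(z)f\|\le C[f]$. For every $\delta>0$,
\begin{equation}\label{appr}
\wt R=R_1+R_2+R_3-2R_0+\sum_{j,l=0}^3R_jT_{jl}R_l+\mathcal E .
\end{equation}
Here $T_{jl}(z)$ are matrices supported in a fixed finite set and uniformly continuous in $z$, and $\|\mathcal Ef\|_*+\sqrt\eps\|\mathcal Ef\|\le\delta[f]$.
\end{proposition}

\begin{proof}
The first bound follows from Lemma~\ref{inv}. By \eqref{comp}, for large $N$ we may replace $\mathbf K$ by $\mathbf K\chi_N$ in \eqref{res}, at the cost of an error $\mathcal E$ of the required size. Now
$$
(I-\mathbf K\chi_N)^{-1}=I+\mathbf K\mathbf M\chi_N,\qquad\mathbf M=(I-\chi_N\mathbf K)^{-1}=I+\chi_N(I-\mathbf K\chi_N)^{-1}\mathbf K .
$$
We regard $\mathbf M$ as an operator in the finite dimensional space of vectors supported in $|x|\le2N$. There all our norms are equivalent, uniformly in $z$. So $\mathbf M(z)$ is a uniformly bounded inverse of a uniformly continuous matrix, and is itself uniformly continuous. Substituting $R_0V_aR_a=R_0-R_a$, we obtain \eqref{appr}.
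\end{proof}

In particular, the matrix elements of $\wt R(z)$ extend continuously to $\eps=0$. We denote the limit by $\wt R(\lambda)$. From now on $\Delta_0$ is a compact interval in the interior of $\Delta$.

\begin{lemma}\label{band}
Let $\lambda_n\in\Delta_0$ and $L_n\to\infty$. Let $f_n,f_n'$ be supported in $|x|\le L_n$, with $[f_n],[f_n']\le1$. Then a subsequence of the functions
$$
\Phi_n(\zeta)=(\wt R(\lambda_n+\zeta/L_n)f_n,f_n')
$$
converges, locally uniformly in $\Im\zeta\ge0$, to an entire function $\Phi$ of exponential type at most $2\tau$. For $\Im\zeta\ge0$ we have $|\Phi(\zeta)|\le C$, with $C$ independent of the sequences.
\end{lemma}

\begin{proof}
First replace $\wt R$ by $R_j$. The contribution of $I-g(H_j)$ converges to a constant along a subsequence. By \eqref{c3}, the rest equals
$$
i\int_0^{\tau L_n}e^{it(\lambda_n+\zeta/L_n)}(e^{-itH_j}g(H_j)f_n,f_n')\,dt+O(1/L_n).
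$$
The integrals are entire functions of type at most $\tau$. By \eqref{c2} they are uniformly bounded in the upper half-plane. By the Phragm\'en--Lindel\"of principle they are bounded by $Ce^{\tau|\Im\zeta|}$ in the lower one, so they form a normal family.

The term $R_jT_{jl}R_l$ gives a finite sum of products of two such functions. Its coefficients, the entries of $T_{jl}(\lambda_n+\zeta/L_n)$, converge to constants along a subsequence. Now let $\delta\to0$ in \eqref{appr} and take a diagonal subsequence. The limit $\Phi$ is a uniform limit, in $\Im\zeta\ge0$, of bounded entire functions of type at most $2\tau$. By the Phragm\'en--Lindel\"of principle, it is such a function itself. The bound on $\Phi$ comes from Proposition~\ref{approx}.
\end{proof}

\subsection{The exceptional set}
The resolvent identity gives
\begin{equation}\label{RR}
R(z)=\wt R(z)-i\wt R(z)B\,(I+iB\wt R(z)B)^{-1}B\wt R(z).
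\end{equation}
Let $\calN$ be the closed set of $\lambda\in\Delta_0$ for which the matrix $I+iB\wt R(\lambda)B$ is singular. For $\lambda\in\calN$ take a unit vector $e\in\Ran B$ in its kernel, and put $u=-i\wt R(\lambda)e$. Then
\begin{equation}\label{u}
Bu=e,\qquad Hu=\lambda u\ \text{ pointwise},\qquad\|u\|_*\le C .
\end{equation}
Let $\one_L'$ be the indicator of the shell $L/2\le|x|\le4L$, and let $m(L)=L^{-1/2}\|\one'_Lu\|$.

\begin{lemma}\label{decay}
We have $m(2^n)\le C2^{-3n/4}$, uniformly in $\lambda\in\calN$ and $e$.
\end{lemma}

\begin{proof}
We shall find $C_1$ such that, for every fixed $\varkappa\ge16$,
\begin{equation}\label{step}
m(\varkappa L)\le C_1\varkappa^{-1}m(L)\quad\text{for all $L\ge L(\varkappa)$ and all $\lambda$, $e$.}
\end{equation}
Since $m$ is bounded, the lemma then follows by iteration, with $\varkappa$ a power of $2$ such that $C_1\le\varkappa^{1/4}$.

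1. For large $L$ put
$$
f=(\wt H-\lambda)(1-\chi_L)u=-(H-\lambda)\chi_Lu=-[H,\chi_L]u .
$$
This vector is supported in $|x|\le4L$, and $\|f\|\le CL^{-1/2}m(L)$. Hence $[f]\le Cm(L)$. Since $\wt R(\lambda)(\wt H-\lambda)$ is the identity on finitely supported vectors, $\wt R(\lambda)f=(1-\chi_L)u$. In particular, we may assume $m(L)\ne0$. By \eqref{u} and the symmetry of $H$, we have $(u,f)=0$, and $(\chi_Lu,f)$ is real. So the flux vanishes:
\begin{equation}\label{flux}
\Im(\wt R(\lambda)f,f)=0 .
\end{equation}

2. Let $\ell=\varkappa L$, and assume $m(\ell)\ne0$. Put $f_1=f/m(L)$ and $f_2=\ell^{-1/2}\one'_\ell u/\|\one'_\ell u\|$. For $z=\lambda+\zeta/\ell$ define
$$
\Lambda_L(\zeta)=(\wt R(z)f_1,f_1),\qquad\Psi_L(\zeta)=(\wt R(z)f_1,f_2).
$$
Then $\Psi_L(0)=m(\varkappa L)/m(L)$. Consider any sequence $L\to\infty$, with $\lambda$ and $e$ depending on $L$. By Lemma~\ref{band}, along a subsequence these functions converge to entire functions $\Lambda$ and $\Psi$, bounded by $C$ in the upper half-plane. Their types are at most $8\tau/\varkappa$ and $8\tau$. To prove \eqref{step}, it suffices to show that $|\Psi(0)|\le C/\varkappa$. All constants $C$, $c$ below are independent of $\varkappa$.

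3. Since $\wt H=H-iB$,
\begin{equation}\label{diss}
\frac{\Im(\wt R(z)f_1,f_1)}{\Im z}=\|\wt R(z)f_1\|^2+\frac{\|B\wt R(z)f_1\|^2}{\Im z}.
\end{equation}
Thus $\Im\Lambda\ge0$ on $\R$, while $\Im\Lambda(0)=0$ by \eqref{flux}. Bernstein's inequality for entire functions gives $|\Lambda''|\le C\varkappa^{-2}$ on $\R$. Hence $\Im\Lambda(s)\le Cs^2/\varkappa^2$.

The last term in \eqref{diss} is subharmonic, because its logarithm is. Also $\partial_z\partial_{\bar z}\|\wt Rf_1\|^2=\|\partial_z\wt Rf_1\|^2$ and $\|f_2\|^2=1/\ell$. Therefore
$$
|\Psi_L'(\zeta)|^2\le\partial_\zeta\partial_{\bar\zeta}\big(\Im\Lambda_L(\zeta)/\Im\zeta\big).
$$
Passing to the limit and using Poisson's formula, we get
\begin{equation}\label{psi}
|\Psi'(\zeta)|^2\le\frac1\pi\int_\R\frac{\Im\Lambda(s)}{|s-\zeta|^4}\,ds\le C\varkappa^{-2}|\zeta|^2,\qquad\Im\zeta=1 .
\end{equation}

4. The supports of $f_1$ and $f_2$ are at distance at least $\ell/4$. Since $\wt H$ has finite range, conjugation by $e^{4c\eps|x|}$ changes it by at most $\eps/2$ if $c>0$ is small. This is the Combes--Thomas argument, and it gives
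$$
|\Psi(\zeta)|\le C\sqrt\varkappa\,(\Im\zeta)^{-1}e^{-c\Im\zeta},\qquad \Im\zeta>0 .
$$
By the Paley--Wiener theorem, $\Psi(\zeta)=\langle\mu,e^{it\zeta}\rangle$ for a distribution $\mu(t)$ supported in $[c,8\tau]$. Choose a Schwartz function $b$ such that $\int e^{its}b(s)ds=e^t/(it)$ near this interval. Then $\Psi(0)=\int\Psi'(s+i)b(s)\,ds$, and \eqref{psi} gives $|\Psi(0)|\le C/\varkappa$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm.sp}$]
By Lemma~\ref{decay}, $\|\one'_{2^n}u\|\le C2^{-n/4}$. So the solutions \eqref{u} are eigenvectors of $H$, and they form a precompact subset of $\mathcal H$. Their norms are at least $1$, and for different $\lambda$ they are orthogonal. Hence $\calN$ is finite.

By \eqref{RR}, near compact subsets of $\Delta_0\setminus\calN$ the matrix elements of $R(z)$ are continuous up to the real axis, and $\|R(z)f\|_*\le C[f]$. A dyadic decomposition gives the norm continuity of $\jb x^{-s}R(z)\jb x^{-s}$ for $s>1/2$. So the spectrum in $\Delta_0\setminus\calN$ is a.c., and $\calN=\sigma_p(H)\cap\Delta_0$.

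Suppose that $u\in\mathcal H$, $Hu=\lambda u$ and $Bu=0$. Then $|(f,u)|=\eps|(\wt R(z)f,u)|\le C\sqrt\eps[f]\,\|u\|$, whence $u=0$. Thus the multiplicities do not exceed the rank of $B$. Since $\lambda_0\notin\calT$ was arbitrary and $\calT$ is finite, the theorem follows.
\end{proof}

\subsection{Existence of the wave operators}
Let $\phi\in C^\infty(\M)$ vanish near all the sets $\calC_a$. Integration by parts shows that $\|(H-H_0)e^{-itH_0}\phi\|$ decays rapidly. Such $\phi$ are dense, so $W_0^+$ exists.

Consider now a channel $a$. The eigenvalues of $h(k)$ form a countable definable set, hence a finite one. By \eqref{eigf} and definable choice, outside a closed null set of $k$ they have an orthonormal family of eigenvectors $\phi_k$ whose eigenvalues $\mu(k)$ and coefficients $c_n(k)$ are analytic. It suffices to treat the vectors
$$
\phi(k,q)=\alpha(k)\phi_k(q),
$$
where $\alpha$ is smooth and supported in a small closed cube of analyticity on which $\mu(k)\in\Delta$. Indeed, as $\lambda_0\notin\calT$ varies, they span a dense subspace of $\Ran\Pi_a$.

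By Proposition~\ref{CLR}, the integral of $|\phi_k(q)|^2$ over the set where $k$ is in the cube and $|E-\mu|\le2\eta$ is $O(\eta^{6\sigma})$ for some $\sigma\in(0,1/3)$. The function $(1-\chi(|E-\mu|/\eta))\phi$ has $H^1$ norm $O(\eta^{-2})$. Taking $\eta=r^{-1/3}$, we get $\|(I-\one_r)\phi\|\le Cr^{-\sigma}$. Let $\phi(t)=e^{-itH_a}\phi=e^{-it\mu(k)}\phi$. Since $\mu(k)$ commutes with $x^a$, this bound and \eqref{c3} give, for every $\nu>0$,
\begin{equation}\label{cook}
\|\one_{t/\tau}\phi(t)\|+\|\one(|x^a|\ge\nu t)\phi(t)\|\le C_\nu t^{-\sigma}.
\end{equation}
For small $\nu$ there is a function $j(y)$, bounded together with its gradient and with $y\cdot\nabla j$, which vanishes where $\min(|y^b|,|y^c|)\le\nu$ and equals $1$ where $|y|\ge1/(2\tau)$ and $|y^a|\le2\nu$. Put $j_t=j(x/t)$. For large $t$ we have $(H-H_a)j_t=0$. By \eqref{cook}, $(1-j_t)\phi(t)\to0$ and
$$
\|(\partial_tj_t+i[H_a,j_t])\phi(t)\|\le Ct^{-1-\sigma}.
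$$
So $e^{itH}j_t\phi(t)$ converges, and $W_a^+$ exists.

States in $\Ran\Pi_a$ stay near the $a$-th slab, uniformly in time, and leave every finite set. Free states leave every slab, and two different slabs have finite intersection. Hence the ranges are orthogonal. This proves Theorem~\ref{thm.sc}(i).

\subsection{Completeness}
For all but finitely many $k$, the operator $h(k)$ is a finite rank perturbation of the a.c.\ operator $E(k,\cdot)$. The perturbation determinant continues analytically across the real axis, away from the finitely many critical values of $E(k,\cdot)$. So $h(k)$ has no singular continuous spectrum. Let $P_j^{\rm ac}$ be the projection onto the a.c.\ subspace of $H_j$. By the Kato--Rosenblum theorem in each fibre and the chain rule (see \cite{Ya}), the limits
$$
\Omega_j=\slim_{t\to+\infty}e^{itH}e^{-itH_j}P_j^{\rm ac}
$$
exist, $\Omega_0=W_0^+$, and $\Ran\Omega_a=\Ran W_0^+\oplus\Ran W_a^+$.

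Let $\psi$ be orthogonal to all these ranges, which reduce $H$. Let $I\subset\Delta_0\setminus\calN$ be a compact interval. By \eqref{c1}, the singular spectrum of $H_j$ is separated from $I$. So Plancherel's theorem gives, for each $\phi\in\mathcal H$,
$$
\int_I\eps\|R_j(z)\phi-R(z)\Omega_j\phi\|^2d\lambda\to0,\qquad\eps\to0 .
$$
Moreover, $(R(z)\Omega_j\phi,R(z)\psi)=0$ and $\int_\R\eps\|R(z)\psi\|^2d\lambda=\pi\|\psi\|^2$. Therefore
\begin{equation}\label{orth}
\int_I\eps\,|(R_j(z)\phi,R(z)\psi)|\,d\lambda\to0 .
\end{equation}

Let $f$ have finite support, and let $\delta>0$. By \eqref{RR} and \eqref{appr}, for $\lambda\in I$,
$$
R(z)f=\sum_{j=0}^3R_j(z)f_j(z)+w(z),\qquad\sqrt\eps\|w(z)\|\le C\delta .
$$
Here $C$ does not depend on $\delta$, and the vectors $f_j(z)$ stay in a bounded subset of a fixed finite dimensional space. Applying \eqref{orth} to a basis of this space, we find
$$
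\pi|(\one_I(H)f,\psi)|=\lim_{\eps\to0}\Big|\int_I\eps\,(R(z)f,R(z)\psi)\,d\lambda\Big|\le C\delta\|\psi\| .
$$
Hence $\one_I(H)\psi=0$. Countably many such intervals cover $\R\setminus(\calT\cup\sigma_p(H))$. So $\psi\in\mathcal H_{\rm pp}(H)$, which proves Theorem~\ref{thm.sc}(ii). \qed

\appendix

\section{The two-dimensional case}

Let $d=2$ and $(k,q)=(p_a,p_b)$. Call $q$ \emph{degenerate at $\lambda$} if there is a line through the origin of $\R^2$ which contains $\nabla_qE(k,q)$ for infinitely many solutions $k$ of $E(k,q)=\lambda$.

\begin{lemma}\label{d2}
For all but finitely many $\lambda$, only finitely many $q$ are degenerate at $\lambda$.
\end{lemma}

\begin{proof}
Put $K=P-q$, $p=K-k$ and $\gamma_i=\tau_c+\tau_ae^{-iK^i}$ for $i=1,2$. Degeneracy means that, for some $n\in\R^2\setminus\{0\}$, the equations
\begin{equation}\label{curves}
\sum_{m=1}^2\operatorname{Re}(\gamma_me^{ip^m})=\omega_b(q)-\lambda,\qquad\sum_{m=1}^2n_m(\tau_c\sin p^m-\tau_b\sin q^m)=0
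\end{equation}
have infinitely many common solutions $p$. We regard both as Laurent polynomials in $e^{ip^1}$ and $e^{ip^2}$.

Suppose that $\gamma_1\gamma_2\ne0$. Then the two polynomials have a common factor. The Newton polygon of the first is the square with vertices $(\pm1,0)$, $(0,\pm1)$, and it contains that of the second. If the first polynomial is irreducible, the two are therefore proportional. Then $\operatorname{Re}\gamma_1=\operatorname{Re}\gamma_2=0$, which leaves finitely many $q$.

If it is reducible, it is a product of two binomials, since the square decomposes only as the Minkowski sum of two of its sides. Expanding the product, we get $\omega_b(q)=\lambda$ and $|\gamma_1|=|\gamma_2|$, that is, $K^1=\pm K^2$. On each of these two circles $\omega_b$ is either constant, in which case we exclude its value, or takes every value finitely many times.

Suppose finally that $\gamma_1=0$; the case $\gamma_2=0$ is symmetric. This fixes $q^1$. If also $\gamma_2=0$, then $q$ is fixed. Otherwise the first equation in \eqref{curves} leaves at most two values of $p^2$. The second then forces $n_1=0$, so that $\tau_c\sin p^2=\tau_b\sin q^2$. This is an algebraic curve in the variables $(p^2,q^2)$, and the first equation expresses $\lambda$ as a trigonometric polynomial on it. Such a function takes all but finitely many of its values only finitely many times.
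\end{proof}

\end{document}
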